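\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{exa}[lem]{Example}
\newtheorem{para}[lem]{}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\findim}{findim}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\Pos}{Pos}
\newcommand{\La}{\Lambda}
\newcommand{\ra}{\rightarrow}
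\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}
\begin{center}
{\large\bf When the finitistic dimension conjecture holds\\ for all endomorphism algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\centerline{\bf Abstract}
\medskip
\begin{quote}
Let $\La$ be a finite-dimensional algebra over an algebraically closed field. We prove that if $\La$ is wild, then every finite-dimensional algebra is the quotient of the endomorphism algebra of a finite-dimensional $\La$-module by a projective idempotent ideal. If $\La$ is tame, then all these endomorphism algebras have finite little finitistic dimension. Consequently, a complex algebra is tame if and only if the Finitistic Dimension Conjecture holds for the endomorphism algebras of all its finite-dimensional modules. We give applications to kernels of cotorsion pairs, Wakamatsu tilting modules and Gorenstein rings.
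\end{quote}

\section{\bf Introduction}

The little finitistic dimension $\findim R$ of a Noetherian ring $R$ is the supremum of the finite projective dimensions of finitely generated $R$-modules. Its finiteness can be read off from infinitely generated tilting modules. Let $\mathcal P^{<\infty}$ ($\mathcal{GP}^{<\infty}$) consist of the finitely generated modules of finite projective (Gorenstein projective) dimension. Angeleri H\"ugel and Trlifaj \cite{AHT} proved that $\findim R<\infty$ exactly when $(\mathcal P^{<\infty})^{\bot_\infty}$ is a tilting class. Wang, Li and Hu \cite[Theorem 1.2]{WLH} proved that this happens exactly when the kernel of the hereditary cotorsion pair generated by $\mathcal P^{<\infty}$, or of the one generated by $\mathcal{GP}^{<\infty}$, is $\Add T$ for a tilting module $T$.

These criteria were aimed at the Finitistic Dimension Conjecture, which predicted that $\findim R<\infty$ for all Artin algebras. A counterexample over $\mathbb C$ has now been given in \cite{OAI}, so the problem is to locate the boundary of the conjecture. We locate it for endomorphism algebras of modules over a fixed algebra $\La$: it is Drozd's boundary between tame and wild type. Our main result is the following dichotomy, in which algebras of finite representation type count as tame.

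\begin{thm}\label{thm:main}
Let $\La$ be a finite-dimensional algebra over an algebraically closed field $k$.
\begin{enumerate}
\item If $\La$ is wild, then for every finite-dimensional $k$-algebra $B$ there are a finite-dimensional $\La$-module $M$ and an idempotent $e$ of $R=\End_\La(M)$ such that $ReR$ is a projective right $R$-module and $R/ReR\cong B$.
\item If $\La$ is tame, then for every finite-dimensional $\La$-module $M$ the algebra $\End_\La(M)$ has finite little finitistic dimension on both sides.
\end{enumerate}
\end{thm}

Part (1) is immediate for strictly wild algebras, where one can take $e=0$. Many wild algebras, including all local ones, are not strictly wild. The definition of wildness gives no control over the additional homomorphisms created by a representation embedding; such control is the extra hypothesis in the notion of a controlled wild algebra \cite{Han}. We assume nothing of this kind.

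The algebras $\End_\La(M)$ in part (2) are usually wild themselves. For $M=\La$ one obtains the Finitistic Dimension Conjecture for tame algebras. The special biserial case is due to Erdmann, Holm, Iyama and Schr\"oer \cite{EHIS}. Like them, we conclude by the theorem of Igusa and Todorov \cite{IT}.

Our first application is a homological characterization of tameness. See \ref{pf:findim} for the proof.

\begin{thm}\label{thm:findim}
The following are equivalent for a finite-dimensional complex algebra $\La$, where $R$ runs through the endomorphism algebras of finite-dimensional $\La$-modules:
\begin{enumerate}
\item $\La$ is tame.
\item $\findim R<\infty$ for every $R$.
\item For every $R$, the kernel of $({}^\bot((\mathcal P^{<\infty})^{\bot_\infty}),(\mathcal P^{<\infty})^{\bot_\infty})$ is $\Add T$ for a tilting $R$-module $T$.
\item For every $R$, the kernel of $({}^\bot((\mathcal{GP}^{<\infty})^{\bot_\infty}),(\mathcal{GP}^{<\infty})^{\bot_\infty})$ is $\Add T$ for a tilting $R$-module $T$.
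\end{enumerate}
\end{thm}

The preprint \cite{OAI} is used only for $(2)\Rightarrow(1)$, and only through the existence of one algebra of infinite finitistic dimension. Thus Theorem \ref{thm:findim} holds over every algebraically closed field over which such an algebra exists. Theorem \ref{thm:main} does not depend on \cite{OAI}.

The second application concerns the two other problems studied in \cite{WLH}: recognizing tilting modules among Wakamatsu tilting modules, and recognizing Gorenstein rings. See \ref{pf:wak}.

\begin{cor}\label{cor:wak}
Let $R$ be the endomorphism algebra of a finite-dimensional module over a tame algebra.
\begin{enumerate}
\item Every Wakamatsu tilting $R$-module of finite projective dimension is tilting.
\item If $R$ has finite self-injective dimension on one side, then $R$ is Gorenstein.
\end{enumerate}
\end{cor}

The two parts of Theorem \ref{thm:main} are proved together. Suppose that $\La$ has a generic module whose endomorphism ring is a split nilpotent extension of $k(x_1,x_2,x_3)$. Deforming the action of this field gives the modules required in (1). If there is no such generic module, we show that every module is a summand of a generator-cogenerator whose endomorphism algebra has global dimension at most three. The least global dimension attainable in this way was studied by Iyama \cite{Iy1,Iy2}. The bound three gives (2), and a Koszul complex argument in the manner of Rouquier \cite{Ro} and Oppermann \cite{Op} shows that it fails for every wild algebra.

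Section 2 fixes notation and states the results we quote. Theorem \ref{thm:main} is proved in Section 3, and the applications are given in Section 4.

\section{\bf Preliminaries}

From now on, $k$ is an algebraically closed field and $\La$ is a finite-dimensional $k$-algebra. Modules are right modules, and $\md\La$ is the category of finite-dimensional ones. For Auslander--Reiten theory and the Harada--Sai lemma we refer to \cite{ARS}.

\vspace{2mm}
\noindent{\bf Notation.} We write $D=\Hom_k(-,k)$, and $\tau$ is the Auslander--Reiten translation. The symbols $\hom$ and $\ext$ denote the $k$-dimensions of $\Hom$ and $\Ext$. Unadorned tensor products are over $k$, and unadorned $\Hom$, $\End$ and $\Ext$ are over $\La$. For a field extension $L$ of $k$ we put $X_L=X\otimes L$. The class $\Add X$ ($\add X$) consists of the summands of (finite) direct sums of copies of $X$. For a class $\mathcal C$ of modules, $\mathcal C^{\bot_\infty}$ is its right orthogonal with respect to all $\Ext^i$, $i\ge1$, and ${}^\bot\mathcal C$ is its left orthogonal with respect to $\Ext^1$. The kernel of a cotorsion pair $(\mathcal A,\mathcal B)$ is $\mathcal A\cap\mathcal B$.

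\vspace{2mm}
\noindent{\bf Tame and wild algebras.} A module is \emph{endofinite} if it has finite length over its endomorphism ring. An indecomposable endofinite module has a local endomorphism ring with nilpotent radical \cite[Section 4]{CB92}. It is \emph{generic} if it has infinite dimension over $k$. By Drozd's theorem \cite{Dr,CB88}, $\La$ is either tame or wild. We use these notions only through the following statements; see \cite[Section 4]{CB91}, and also \cite{CB92,Si} for the version of (2) with arbitrary modules.

\begin{lem}\label{lem:CB}
\begin{enumerate}
\item If $\La$ is tame, then $\End(G)/\rad\End(G)\cong k(x)$ for every generic module $G$.
\item If $\La$ is wild, there is a $k\langle x,y\rangle$-$\La$-bimodule $\mathbb L$, free of finite rank over $k\langle x,y\rangle$, such that $-\otimes_{k\langle x,y\rangle}\mathbb L$ preserves indecomposability of arbitrary modules.
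\end{enumerate}
\end{lem}

\vspace{2mm}
\noindent{\bf Generator-cogenerators.} A \emph{generator-cogenerator} is a module $V\in\md\La$ with $\La\oplus D\La\in\add V$. A short exact sequence is \emph{$V$-exact} if it remains exact under $\Hom(V,-)$.

\begin{lem}\label{lem:quoted}
\begin{enumerate}
\item {\rm(Auslander; see \cite[Lemma 2.1]{EHIS})} Let $V$ be a generator-cogenerator over an Artin algebra. Then $\gldim\End(V)\le3$ if and only if every finitely generated module $X$ has a $V$-exact sequence $0\ra V_1\ra V_0\ra X\ra0$ with $V_0,V_1\in\add V$.
\item {\rm(\cite{Iy1})} Every $M\in\md\La$ is a summand of a generator-cogenerator $V$ with $\gldim\End(V)<\infty$.
\item {\rm(\cite{IT})} If $\Gamma$ is an Artin algebra with $\gldim\Gamma\le3$ and $e\in\Gamma$ is an idempotent, then $e\Gamma e$ has finite little finitistic dimension on both sides.
\end{enumerate}
\end{lem}

\vspace{2mm}
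\noindent{\bf Relative homology.} Let $V$ be a generator-cogenerator and put $V^\sharp=\tau V\oplus D\La$. We recall some facts from \cite{AS}. A short exact sequence in $\md\La$ is $V$-exact if and only if it remains exact under $\Hom(-,V^\sharp)$. These sequences form an exact structure on $\md\La$ with enough projectives and enough injectives, which are $\add V$ and $\add V^\sharp$, respectively. We denote its extension groups by $\Ext^i_V$, so that $\Ext^1_V$ is a subbifunctor of $\Ext^1$.

The minimal right $\add V$-approximation $P_X\ra X$ is called the \emph{$V$-cover} of $X$, and its kernel is $\Omega_VX$. The dimension of $P_X$ is at most a constant multiple of $\dim X$. A module $Y$ is \emph{$V$-torsionless} if there is a $V$-exact sequence $0\ra Y\ra P\ra X\ra0$ with $P\in\add V$. Such modules are closed under finite sums and summands. We write $\underline{\Hom}_V$ and $\overline{\Hom}_V$ for $\Hom$ modulo the maps factoring through $\add V$ and $\add V^\sharp$, respectively. Finally, put
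$$\mathcal A_V=\{X\in\md\La\mid \Ext^1_V(X,V)=0\}.$$

\begin{lem}\label{lem:omega}
The operator $\Omega_V$ induces a bijection from the isomorphism classes of indecomposables in $\mathcal A_V\setminus\add V$ to those of indecomposable $V$-torsionless modules outside $\add V$.
\end{lem}
\begin{proof}
For $X\in\mathcal A_V$, the inclusion $\Omega_VX\ra P_X$ is a left $\add V$-approximation. Hence every map $\Omega_VX\ra\Omega_VX'$ is induced by a map $f\colon X\ra X'$. If it factors through $\add V$, then it extends to a map $P_X\ra\Omega_VX'$, and $f$ factors through $P_{X'}$. Thus $\Omega_V$ is fully faithful on $\mathcal A_V$ modulo $\add V$. Moreover, $\Omega_VX$ has no nonzero summand in $\add V$: the projection onto such a summand would extend to $P_X$, contrary to minimality. So the map is well defined and injective.

Let $Y$ be $V$-torsionless and $j\colon Y\ra P$ a left $\add V$-approximation. The defining embedding of $Y$ factors through $j$, so $j$ is injective and $\Hom(j,V^\sharp)$ is surjective. Therefore $0\ra Y\ra P\ra X\ra0$ is $V$-exact, where $X$ is the cokernel of $j$. Then $X\in\mathcal A_V$, and $Y\cong\Omega_VX$ up to summands in $\add V$. This proves surjectivity.
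\end{proof}

\vspace{2mm}
\noindent{\bf Matrix functors.} Given $A\in\md\La$ and $a\in A^r$, define
$$\varphi(X)=\{f(a)\mid f\in\Hom(A,X)\}\subseteq X^r$$
for arbitrary $\La$-modules $X$. We call $\varphi$ a \emph{matrix functor}. Matrix functors commute with direct sums, and they are closed under finite sums and coordinate projections. The next lemma is standard (compare \cite[Section 4]{CB92}).

\begin{lem}\label{lem:matrix}
\begin{enumerate}
\item For each matrix functor $\varphi$ there is $M\in\md\La$ such that $\varphi$ is exact on all $M$-exact sequences of arbitrary modules.
\item Let $L$ be a field extension of $k$, $G\in\md\La_L$ and $m\in G^r$. Then $\End_\La(G)\,m=\varphi(G)$ for some matrix functor $\varphi$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $A'$ be the quotient of $A$ by the submodule generated by the coordinates of $a$. The sequence $0\ra\Hom(A',-)\ra\Hom(A,-)\ra\varphi\ra0$ is exact, so $M=A\oplus A'$ will do.

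(2) Let $A$ run through the finitely generated $\La$-submodules of $G$ containing the coordinates of $m$. The $L$-subspaces $\{f(m)\mid f\in\Hom(A,G)\}$ of $G^r$ decrease as $A$ grows, so one of them is smallest. If $m'$ belongs to it, the sets $\{f\in\Hom(A,G)\mid f(m)=m'\}$ form an inverse system of nonempty finite-dimensional affine spaces over $L$. The limit of such a system is nonempty, so $m'\in\End_\La(G)\,m$. The other inclusion is clear.
\end{proof}

\section{\bf Proof of Theorem \ref{thm:main}}

Throughout this section, $K=k(x_1,x_2,x_3)$. We call a nonzero module $G\in\md\La_K$ \emph{$K$-generic} if
$$\End_\La(G)=K\oplus J\quad\text{for a nilpotent ideal }J.$$
The endomorphisms here are not required to be $K$-linear. We first show that one such module gives the conclusion of Theorem \ref{thm:main}(1). The use of the submodule $JG$ to produce a projective ideal goes back to Dlab and Ringel \cite{DR} and Iyama \cite{Iy1}.

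\begin{prop}\label{prop:universal}
Suppose that $\La$ has a $K$-generic module, and let $B$ be a finite-dimensional $k$-algebra. Then there are $M\in\md\La$ and an idempotent $e$ of $R=\End(M)$ such that $ReR$ is a projective right $R$-module and $R/ReR\cong B$.
\end{prop}
\begin{proof}
It is enough to find modules $N_1\subseteq N$ in $\md\La$ such that
\begin{equation}\label{eq:trace}
\Hom(N_1,N)=\Hom(N_1,N_1)\quad\text{and}\quad\End(N)/\Hom(N,N_1)\cong B.
\end{equation}
Indeed, take $M=N\oplus N_1$ and let $e$ be the projection onto the second summand. By the first equality, $ReR=\Hom(M,N_1\oplus N_1)$, which is projective. The quotient $R/ReR$ is $\End(N)/\Hom(N,N_1)$.

For fixed dimensions, the existence of $N_1\subseteq N$ satisfying \eqref{eq:trace} is a first-order statement about the field, with parameters in $k$. The conditions are preserved by field extension, and $k$ is an elementary subfield of the algebraic closure of $K$. It therefore suffices to solve \eqref{eq:trace} for $\La_K$ and $B_K$.

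Let $G$ be $K$-generic. Since $J$ is nilpotent, $JG\ne G$, and so $\Hom_\La(G,JG)=J$. Let $h\colon JG\ra G$ be $\La$-linear. No $f\in J$ is injective, so $hf$ is not invertible and lies in $J$. Consequently
\begin{equation}\label{eq:JG}
\Hom_\La(JG,G)=\Hom_\La(JG,JG).
\end{equation}

Put $S=K[\epsilon_1,\epsilon_2,\epsilon_3]/(\epsilon_1,\epsilon_2,\epsilon_3)^2$, and let $\delta\colon K\ra S$ be the $k$-algebra homomorphism with $\delta(x_i)=x_i+\epsilon_i$. For $Y\in\md S$, define
$$\Phi Y=G\otimes_{K,\delta}Y\ \supseteq\ \Phi_1Y=JG\otimes_{K,\delta}Y,$$
where $Y$ is regarded as a $K$-space through $\delta$. We make these into $\La_K$-modules using the \emph{other} action of $K$ on $Y$, given by $K\subseteq S$. The two actions agree on the simple $S$-module. Hence $\Phi Y$ has a finite filtration with factors $G$ and belongs to $\md\La_K$.

As a $\La$-module, $\Phi Y$ is a finite direct sum of copies of $G$. Therefore
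$$\Hom_\La(\Phi Y',\Phi Y)=\Hom_{\delta(K)}(Y',Y)\oplus\Hom_\La(\Phi Y',\Phi_1Y).$$
Both summands are stable under composition on either side with the scalars from $K\subseteq S$. So a map is $K$-linear if and only if both of its components are. Since $K$ and $\delta(K)$ generate $S$, we obtain
\begin{equation}\label{eq:Phi}
\Hom_{\La_K}(\Phi Y',\Phi Y)=\Hom_S(Y',Y)\oplus\Hom_{\La_K}(\Phi Y',\Phi_1Y).
\end{equation}

By \cite{Br}, $B$ is isomorphic to the common centralizer of two operators $\xi,\eta$ on a finite-dimensional $k$-space $W$. Let $Y=W_K\oplus W_K$, where $\epsilon_1,\epsilon_2,\epsilon_3$ map the first summand to the second by $1,\xi,\eta$ and annihilate the second. The second summand $Y_0$ is the socle of $Y$, and $\End_S(Y)/\Hom_S(Y,Y_0)\cong B_K$. Set
$$N=\Phi Y,\qquad N_1=\Phi_1Y+\Phi Y_0.$$
A $\La_K$-map $N_1\ra N$ preserves $\Phi_1Y$ by \eqref{eq:JG}. It sends $\Phi Y_0$ into $N_1$ by \eqref{eq:Phi}, because $S$-maps preserve socles. This gives the first condition in \eqref{eq:trace}. Since $N/N_1\cong(G/JG)\otimes_{K,\delta}(Y/Y_0)$ and $G/JG\neq0$, a map $\Phi f$ has image in $N_1$ exactly when $f(Y)\subseteq Y_0$. The second condition now follows from \eqref{eq:Phi}.
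\end{proof}

The next lemma is our source of $K$-generic modules. A $k$-linear subfunctor $H$ of $\Ext^1(N,-)$ on $\md\La$ extends to arbitrary direct sums of finite-dimensional modules by $H(\bigoplus X_i)=\bigoplus H(X_i)$. This extension is functorial for all $\La$-maps between such sums.

\begin{lem}\label{lem:key}
Let $\mathcal S$ be a set of pairwise nonisomorphic indecomposables in $\md\La$, let $N,Z\in\md\La$, and put $A=\End(N)$. Let $F\subseteq H$ be $k$-linear subfunctors of $\Ext^1(N,-)$ such that $H$ is stable under the right action of $A$. Assume the following.
\begin{enumerate}
\item[$(*)$] Let $0\ra\wh X\xrightarrow{\iota}E\xrightarrow{\pi}N^{(b)}\ra0$ be exact, where $b$ is a cardinal, $\wh X$ is a direct sum of modules from $\mathcal S$, and all components of the extension class lie in $F(\wh X)$. Then for each $h\in\End(E)$ there are $g\in\End(\wh X)$ and $\rho\in\End(E)$ such that $h\iota=\iota g+\rho\iota$, the map $\rho$ factors through $\Add Z$, and $(\rho\iota)_*H(\wh X)=0$.
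\end{enumerate}
If $\La$ has no $K$-generic module, then:
\begin{enumerate}
\item $\dim F$ is bounded on $\mathcal S$.
\item For each $d$, only finitely many $X\in\mathcal S$ with $\dim X\le d$ have $F(X)\ne0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $U_1,\dots,U_6$ be the $K$-lines in $K^2$ spanned by
$$u_1=(1,0),\quad u_2=(0,1),\quad u_3=(1,1),\quad u_{3+i}=(1,x_i)\quad(i=1,2,3).$$
A $k$-linear endomorphism of $K^2$ preserving these lines has the form $\phi\oplus\phi$, with $\phi$ commuting with each $x_i$. It is therefore multiplication by an element of $K$.

Assume that (1) or (2) fails. We shall construct a finite sum $\wh X=\bigoplus_iX_i\otimes Q_i$, with distinct $X_i\in\mathcal S$ and finite-dimensional $K$-spaces $Q_i$, and a $K$-linear map $c\colon K^r\ra F(\wh X)$. Write
$$W=c(K^r)A\subseteq H(\wh X),\qquad \mathfrak r=\bigoplus_{i,l}\rad(X_i,X_l)\otimes\Hom_k(Q_i,Q_l).$$
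Here $\mathfrak r$ is a nilpotent ideal of $\End_\La(\wh X)$, with quotient $\prod_i\End_k(Q_i)$. The construction will have the following property.
\begin{enumerate}
\item[$(\dagger)$] Every $g\in\End_\La(\wh X)$ with $g_*W\subseteq W$ is congruent modulo $\mathfrak r$ to a scalar in $K$. This scalar is zero if $g_*H(\wh X)\subseteq W$.
\end{enumerate}

\emph{Step 1: the construction when {\rm(1)} fails.} Put $a=\dim A$ and choose $X\in\mathcal S$ with $\dim F(X)>6a^2$. Take a composition series $0=H_0\subset H_1\subset\dots\subset H_m=H(X)$ of $\End(X)$-$A$-bimodules. The radical of $\End(X)$ annihilates the factors, so they are simple $A$-modules and have dimension at most $a$. The \emph{position} of a nonzero element is the least $p$ such that it lies in $H_p$. If $\Pos(W')$ denotes the set of positions occurring in a subspace $W'$, then
$$|\Pos(W')|\le\dim W'\le a\,|\Pos(W')|.$$
We can therefore choose $c_1,\dots,c_6\in F(X)$ successively so that the position $p_j$ of $c_j$ is the largest element of $\Pos(F(X))\setminus\Pos(\sum_{l<j}c_lA)$. Then $p_1>\dots>p_6$.

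Set $\wh X=X\otimes K^2$, and let $c\colon K^6\ra F(X)\otimes K^2$ send the $j$-th basis vector to $c_j\otimes u_j$. Thus $W=\sum_lc_lA\otimes U_l$. We claim that the graded piece of $W$ at $p_j$, for the filtration $H_p\otimes K^2$, is
$$(H_{p_j}/H_{p_j-1})\otimes U_j.$$
Suppose that $\sum_lw_l\in H_{p_j}\otimes K^2$, with $w_l\in c_lA\otimes U_l$. The terms with $l>j$ lie in $H_{p_j-1}\otimes K^2$. The sum of the terms with $l<j$ lies in $(H_{p_j}\cap\sum_{l<j}c_lA)\otimes K^2$, and hence in $H_{p_j-1}\otimes K^2$ by the choice of $p_j$. So only $w_j$ contributes, and $c_jA$ maps onto the simple factor. This proves the claim.

An endomorphism $g$ acts on each graded piece of $H(\wh X)$ through its residue $\bar g\in\End_k(K^2)$. If $g_*W\subseteq W$, then $\bar g$ preserves all six lines and is a scalar. If $g_*H(\wh X)\subseteq W$, then also $\bar g(K^2)\subseteq U_1$, so $\bar g=0$. Thus $(\dagger)$ holds.

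\emph{Step 2: the construction when {\rm(2)} fails.} Let $(X_i)$ be an infinite family in $\mathcal S$ of bounded dimension with $F(X_i)\ne0$. Let $F_t(X_i)\subseteq F(X_i)$ be the sum of the images of $F$ under all composites of $t$ nonisomorphisms between members of the family. By the Harada--Sai lemma, $F_t=0$ for large $t$. Take the largest $t$ for which infinitely many $F_t(X_i)$ are nonzero. Retain only the infinitely many indices with $F_t(X_i)\ne0=F_{t+1}(X_i)$, and choose $0\ne c_i\in F_t(X_i)$. Then every nonisomorphism $X_i\ra X_l$ annihilates $c_i$.

For a set $T$ of indices, consider the subalgebra
$$A_T=\{\alpha\in A\mid c_i\alpha\in kc_i\text{ for all }i\in T\}.$$
Choose an infinite $T$ with $\dim A_T$ maximal. Passing to an infinite subset does not change $A_T$, and $A_T$ has only finitely many characters. So we may assume that $A_T$ acts on all $c_i$, $i\in T$, by the same character $\chi$. Choose a finite nonempty $T_0\subseteq T$ with $A_{T_0}=A_T$, and six distinct indices $i_1,\dots,i_6\in T\setminus T_0$. Put $Q_i=K^2$ for $i\in T_0$ and $Q_{i_j}=K^2/U_j$, with natural maps $q_i\colon K^2\ra Q_i$. Summing over these finitely many indices, define
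$$\wh X=\bigoplus_iX_i\otimes Q_i,\qquad c(u)=\sum_ic_i\otimes q_i(u)\quad(u\in K^2).$$

Every $w\in W$ can be written as $\sum_sc(v_s)\alpha_s$, with $\alpha_s\in A$ and with $v_s\in K^2$ linearly independent over $k$. Suppose that $w\in\bigoplus_ic_i\otimes Q_i$. The components indexed by $T_0$ show that $\alpha_s\in A_{T_0}=A_T$, so $w=c(\sum_s\chi(\alpha_s)v_s)$. Hence
$$W\cap\bigoplus_ic_i\otimes Q_i=c(K^2).$$
An endomorphism $g$ acts on $\bigoplus_ic_i\otimes Q_i$ through its residues $\bar g_i\in\End_k(Q_i)$. If $g_*W\subseteq W$, there is thus a $k$-linear endomorphism $\phi$ of $K^2$ with $\bar g_iq_i=q_i\phi$ for all $i$. It preserves the six lines, so $\phi$ and all $\bar g_i$ are the same scalar. If $g_*H(\wh X)\subseteq W$, this scalar is zero, since $c(K^2)\ne\bigoplus_ic_i\otimes Q_i$. Again $(\dagger)$ holds.

\emph{Step 3: a retraction onto $K$.} The map $c$ defines an extension of $\La_K$-modules
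$$0\ra\wh X\xrightarrow{\iota}E\xrightarrow{\pi}N\otimes K^r\ra0.$$
Regarded over $\La$, it is a sequence as in $(*)$, and the kernel of $\iota_*\colon\Ext^1(N,\wh X)\ra\Ext^1(N,E)$ is $W$. For $h\in\End_\La(E)$, condition $(*)$ provides $g$ such that
$$h_*\iota_*=\iota_*g_*\quad\text{on }H(\wh X).$$
Any $g$ with this property preserves $W$, and the difference of two of them sends $H(\wh X)$ into $W$. By $(\dagger)$, the scalar residue of $g$ depends only on $h$. We obtain a ring homomorphism $\theta\colon\End_\La(E)\ra K$ which is the identity on $K$.

Suppose that $\theta(h)=0$, and take $g,\rho$ as in $(*)$. Then $g\in\mathfrak r$ and $(h-\rho)\iota=\iota g$, so a power of $h-\rho$ factors through $\pi$. Hence a power of $h$ factors through $\Add(Z\oplus N)$.

\emph{Step 4: the generic module.} Decompose $E$ into indecomposable $\La_K$-modules. One of the corresponding idempotents is sent to $1$ by $\theta$; let $G$ be its image. Then $\theta$ restricts to a retraction $\End_\La(G)\ra K$.

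We claim that $G$ has no finite-dimensional indecomposable $\La$-summand $Y$. Otherwise, the inclusion and the projection induce $\La_K$-maps
$$Y_K\ra G\ra\Hom_k(K,Y)=Y\otimes\Hom_k(K,k).$$
The last module is a direct sum of copies of $Y_K$. The composite is given by an element of $\End(Y)\otimes\Hom_k(K,k)$ whose value at $1$ is the identity of $Y$. Some component $Y_K\ra Y_K$ therefore lies outside $\rad\End(Y)\otimes K$ and is invertible. It follows that $G\cong Y_K$. But then $G\cong G\oplus G$ over $\La$, so $\End_\La(G)$ is a $2\times2$ matrix ring and has no homomorphism onto a field. The claim follows.

By Step 3, an idempotent in the kernel of $\End_\La(G)\ra K$ has its image in $\Add(Z\oplus N)$. Every nonzero module in this class has a finite-dimensional indecomposable summand, so the idempotent is zero. Hence $G$ is indecomposable over $\La$. It is endofinite, so $\End_\La(G)$ is local with nilpotent radical, and this radical is the kernel of $\theta$. Thus $G$ is $K$-generic, a contradiction.
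\end{proof}

For a generator-cogenerator $V$, let $\nu_V(X)$ be the number of indecomposable summands of the $V$-cover $P_X$ which are not in $\add V^\sharp$, counted with multiplicity.

\begin{lem}\label{lem:cover}
Suppose that $\La$ has no $K$-generic module. Let $V$ be a generator-cogenerator and $\varepsilon>0$. Then $\nu_V(X)\le\varepsilon\dim X$ for all but finitely many indecomposable $X\in\mathcal A_V$, up to isomorphism.
\end{lem}
\begin{proof}
We apply Lemma \ref{lem:key} twice. All liftings and extensions of maps between infinite sums are made one summand at a time; this is possible because a finite-dimensional module maps into a finite subsum.

First fix a $V$-exact sequence
\begin{equation}\label{eq:C}
0\ra V\ra I\xrightarrow{q}C\ra0\quad\text{with }I\in\add V^\sharp.
\end{equation}
Let $\mathcal S$ represent the indecomposables of $\mathcal A_V$. Take $N=C$, $Z=I$ and $H=\Ext^1_V(C,-)$, and let $F$ be the image of the connecting map $\Hom(V,-)\ra H$. Then $F\cong\overline{\Hom}_V(V,-)$.

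A sequence as in $(*)$ is a pushout of $0\ra V^{(b)}\ra I^{(b)}\ra C^{(b)}\ra0$ along a map $u\colon V^{(b)}\ra\wh X$. Let $w\colon I^{(b)}\ra E$ be the induced map. Since $\mathcal S\subseteq\mathcal A_V$, the map $\pi h\iota$ lifts to $s\colon\wh X\ra I^{(b)}$, and then $h\iota-ws=\iota g$ for some $g$. As $I\in\add V^\sharp$, the map $su$ extends to $I^{(b)}$, so $s=s'\iota$ for some $s'\colon E\ra I^{(b)}$. Put $\rho=ws'$. We have $s_*H(\wh X)=0$ because $\Ext^1_V(C,I)=0$. Thus $(*)$ holds.

For the second application, let $\mathcal S$ represent the modules $\Omega_VX$ with $X$ indecomposable in $\mathcal A_V\setminus\add V$; see Lemma \ref{lem:omega}. Take $N=V^\sharp$, $Z=V$ and
$$F(Y)=H(Y)=\{\xi\in\Ext^1_V(N,Y)\mid f_*\xi=0\text{ for all }f\colon Y\ra V\}.$$
Since $\Omega_VX\ra P_X$ is a left $\add V$-approximation, $F(\Omega_VX)$ is the image of the connecting map from $\Hom(N,X)$. Hence $F(\Omega_VX)\cong\underline{\Hom}_V(V^\sharp,X)$.

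A sequence $0\ra\wh Y\xrightarrow{\iota}E\xrightarrow{\pi}N^{(b)}\ra0$ as in $(*)$ is now a pullback of a direct sum $0\ra\wh Y\xrightarrow{j}\wh P\ra\wh X\ra0$ of $V$-cover sequences. In particular it is $V$-exact, and $j=w\iota$ for some $w\colon E\ra\wh P$. Extend $\pi h\iota$ along $j$, and lift the extension to a map $t\colon\wh P\ra E$. Then $h\iota-tj=\iota g$ for some $g$. Since $j_*H(\wh Y)=0$, condition $(*)$ holds with $\rho=tw$.

Recall that $\Omega_V$ is injective on the isomorphism classes in question and increases dimensions by at most a constant factor. The two applications show that
$$\beta(X)=\dim\overline{\Hom}_V(V,X)+\dim\underline{\Hom}_V(V^\sharp,X)$$
is bounded on the indecomposables of $\mathcal A_V$, and is nonzero on only finitely many of any given dimension. It remains to bound $\nu_V$ by a constant multiple of $\beta$.

Let $P$ be an indecomposable summand of $V$ outside $\add V^\sharp$. Its multiplicity in $P_X$ is the codimension in $\Hom(P,X)$ of the maps factoring through a radical map from $P$ to a module in $\add V$. A composite $P\ra V^\sharp\ra X$ is of this kind whenever the second map factors through $\add V$, because $P$ is not a summand of $V^\sharp$. So the multiplicity is at most
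$$\dim\overline{\Hom}_V(P,X)+\hom(P,V^\sharp)\dim\underline{\Hom}_V(V^\sharp,X),$$
as required.
\end{proof}

To use this estimate along a resolution, we work with sequences of modules. Fix positive integers $s_1,s_2,\dots$. By a \emph{sequence} we mean modules $X_n\in\md\La$ with $\dim X_n=O(s_n)$. For numbers $a_n,b_n$, write $a_n\sim b_n$ if $(a_n-b_n)/s_n\ra0$. A sequence is \emph{negligible} if $\dim X_n\sim0$. It is \emph{diffuse} if $\mu_Z(X_n)\sim0$ for each indecomposable $Z$, where $\mu_Z$ denotes the multiplicity of $Z$ as a direct summand.

\begin{lem}\label{lem:lipschitz}
Suppose that there are epimorphisms $X_n\ra Y_n$ with negligible kernels. Then $f(X_n)\sim f(Y_n)$ for each of the functions
$$\hom(N,-),\quad\hom(-,N),\quad\ext^i_V(-,N),\quad\mu_Z,\quad X\mapsto\mu_Z(P_X),\quad\nu_V,$$
where $N$, $V$, $Z$ and $i$ are fixed.
\end{lem}
\begin{proof}
For the first two functions, the long exact sequences bound the difference by a constant multiple of the dimension of the kernel. The other functions are integral linear combinations of these. For $\ext^i_V(-,N)$, use a relative injective resolution of $N$. Each of $\mu_Z(X)$ and $\mu_Z(P_X)$ is the dimension of the cokernel of $\Hom(z,X)$, where $z\colon Z\ra Z'$ is left almost split in $\md\La$, respectively in $\add V$ (we may assume $Z\in\add V$ in the second case). That dimension is $\hom(Z,X)-\hom(Z',X)+\hom(\operatorname{coker}z,X)$.
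\end{proof}

\begin{lem}\label{lem:diffuse}
Suppose that $\La$ has no $K$-generic module. Let $V$ be a generator-cogenerator and $(X_n)$ a diffuse sequence with $\ext^1_V(X_n,V)\sim0$. Then $\nu_V(X_n)\sim0$, and $(\Omega_VX_n)$ is diffuse.
\end{lem}
\begin{proof}
Put $e_n=\ext^1_V(X_n,V)$ and form the universal $V$-exact extension
$$0\ra V^{e_n}\ra\wt X_n\ra X_n\ra0.$$
Then $\wt X_n\in\mathcal A_V$, and $(\wt X_n)$ is diffuse by Lemma \ref{lem:lipschitz}. For each $\varepsilon>0$, the finitely many exceptions in Lemma \ref{lem:cover} occur in $\wt X_n$ with multiplicities $o(s_n)$. Thus $\nu_V(\wt X_n)\le\varepsilon\dim\wt X_n+o(s_n)$, and we get $\nu_V(X_n)\sim\nu_V(\wt X_n)\sim0$.

There is a right $\add V$-approximation $P_{X_n}\oplus V^{e_n}\ra\wt X_n$ with kernel $\Omega_VX_n$. Hence, for some $P_n\in\add V$,
$$P_{X_n}\oplus V^{e_n}\cong P_{\wt X_n}\oplus P_n,\qquad\Omega_VX_n\cong\Omega_V\wt X_n\oplus P_n.$$
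The first isomorphism and Lemma \ref{lem:lipschitz} show that $(P_n)$ is negligible. By Lemma \ref{lem:omega}, $(\Omega_V\wt X_n)$ is diffuse. So $(\Omega_VX_n)$ is diffuse.
\end{proof}

For $j\ge1$, consider the following condition on a generator-cogenerator $V$.
\begin{enumerate}
\item[$(P_j)$] For every choice of $(s_n)$, each diffuse sequence $(X_n)$ satisfying $\ext^i_V(X_n,V)\sim0$ for $1\le i\le j$ is negligible.
\end{enumerate}

\begin{lem}\label{lem:step}
Suppose that $\La$ has no $K$-generic module. If $V$ satisfies $(P_{j+1})$ with $j\ge1$, then $V$ is a summand of a generator-cogenerator $V'$ satisfying $(P_j)$.
\end{lem}
\begin{proof}
Take the sequence \eqref{eq:C}. Let $C'$ be obtained from $C$ by deleting all indecomposable summands in $\add V^\sharp$, and put $V'=V\oplus C'$.

We first show that no indecomposable summand $L$ of $C'$ lies in $\add(V')^\sharp=\add(V^\sharp\oplus\tau C')$. Otherwise there is an almost split sequence $\xi\colon0\ra L\ra E\ra L'\ra0$ with $L'$ a summand of $C'$. Let $p\colon C\ra L'$ be a split epimorphism. The map $pq\colon I\ra L'$ is not a split epimorphism, since $L'\notin\add V^\sharp$. So it lifts to $E$, and $p^*\xi$ is the pushout of \eqref{eq:C} along a map $u\colon V\ra L$. Since $L$ is a summand of $C$ and \eqref{eq:C} is $V$-exact, $u$ factors through some map $V\ra I$. Every such map extends along the inclusion in \eqref{eq:C}. Hence $p^*\xi=0$, and so $\xi=0$, which is absurd.

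Now let $(X_n)$ be diffuse with $\ext^i_{V'}(X_n,V')\sim0$ for $1\le i\le j$, and put $X_n^i=\Omega_{V'}^iX_n$. Repeated application of Lemma \ref{lem:diffuse} to $V'$ gives $\nu_{V'}(X_n^i)\sim0$ for $0\le i<j$. Fix such an $i$. By the preceding paragraph, the $V'$-cover of $X_n^i$ has the form $P_n\oplus L_n$, with $P_n\in\add V$ and $(L_n)$ negligible. Composing with the $V$-cover $P_{L_n}\ra L_n$, we obtain a $V$-exact sequence
$$0\ra Y_n\ra P_n\oplus P_{L_n}\ra X_n^i\ra0$$
and an epimorphism $Y_n\ra X_n^{i+1}$ with negligible kernel $\Omega_VL_n$. For any fixed $N$,
$$\ext^1_V(X_n^i,N)=\hom(Y_n,N)-\hom(P_n\oplus P_{L_n},N)+\hom(X_n^i,N),$$
and the $V'$-cover gives the corresponding formula for $\ext^1_{V'}$. Lemma \ref{lem:lipschitz} and dimension shifting therefore yield
$$\ext^1_V(X_n^i,N)\sim\ext^1_{V'}(X_n^i,N),\qquad\ext^{l+1}_V(X_n^i,N)\sim\ext^l_V(X_n^{i+1},N)\quad(l\ge1).$$
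Combining these relations for $0\le i<j$ and taking $N=V'$, we find
$$\ext^i_V(X_n,V\oplus C')\sim\ext^i_{V'}(X_n,V')\sim0\quad(1\le i\le j).$$
Also $\Ext^{j+1}_V(X_n,V)\cong\Ext^j_V(X_n,C')$ by \eqref{eq:C}. So $(P_{j+1})$ for $V$ shows that $(X_n)$ is negligible.
\end{proof}

The last paragraph of the next proof is a relative form of the standard argument for torsionless-finite algebras; see \cite{Ri}.

\begin{prop}\label{prop:three}
If $\La$ has no $K$-generic module, then every $M\in\md\La$ is a summand of a generator-cogenerator $T$ with $\gldim\End(T)\le3$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:quoted}(2), $M$ is a summand of a generator-cogenerator $V$ such that $\Omega_V^d=0$ for some $d\ge1$. We check that $V$ satisfies $(P_d)$. Let $(X_n)$ be as in that condition. By Lemma \ref{lem:diffuse}, all the sequences $(\Omega_V^iX_n)$ with $i\le d$ are diffuse. If $(\Omega_V^{i+1}X_n)$ is negligible, then the $V$-covers of the modules $\Omega_V^iX_n$ form a diffuse sequence by Lemma \ref{lem:lipschitz}. A diffuse sequence in $\add V$ is negligible, so $(\Omega_V^iX_n)$ is negligible. Descending induction proves $(P_d)$.

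Applying Lemma \ref{lem:step} repeatedly, we may enlarge $V$ so that it satisfies $(P_1)$. Then $\mathcal A_V$ has only finitely many indecomposables. Indeed, infinitely many pairwise nonisomorphic ones would form a diffuse, nonnegligible sequence for $s_n=\dim X_n$. By Lemma \ref{lem:omega}, the $V$-torsionless modules form a class $\add T$, and we may assume that $V$ is a summand of $T$.

For $X\in\md\La$, a right $\add T$-approximation gives a $T$-exact sequence $0\ra Y\ra T_0\ra X\ra0$. This sequence is $V$-exact and $T_0$ is $V$-torsionless. Admissible monomorphisms in an exact category are closed under composition, so $Y$ is $V$-torsionless. Thus $Y\in\add T$, and Lemma \ref{lem:quoted}(1) applies.
\end{proof}

\begin{prop}\label{prop:wild}
If $\La$ is wild, there is $M\in\md\La$ such that $\gldim\End(V)\ge4$ for every generator-cogenerator $V$ having $M$ as a summand.
\end{prop}
\begin{proof}
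The field $L=k(x,y)$ is an indecomposable $k\langle x,y\rangle$-module. By Lemma \ref{lem:CB}(2), the module $G=L\otimes_{k\langle x,y\rangle}\mathbb L\in\md\La_L$ is indecomposable over $\La$. So $E=\End_\La(G)$ is local, and $L$ embeds in $\Delta=E/\rad E$. Let $U$ be a simple $E$-submodule of $G$. Then $\End_E(U)\cong\Delta^{\rm op}$ contains a rational function field $k(z_1,z_2)$. The operators $z_1,z_2$ are $L$-linear, since $L\subseteq E$.

The set $\{(u,z_1u,z_2u,z_1z_2u)\mid u\in U\}$ is a cyclic $E$-submodule of $G^4$. By Lemma \ref{lem:matrix}(2), it equals $\varphi(G)$ for a matrix functor $\varphi$. Write the elements of $\varphi(X)$ as $m=(m_{00},m_{10},m_{01},m_{11})$. Define three more matrix functors:
\begin{itemize}
\item $\varphi_1(X)\subseteq X^2$ is spanned by the pairs $(m_{00},m_{10})$ and $(m_{01},m_{11})$;
\item $\varphi_2(X)\subseteq X^2$ is spanned by the pairs $(m_{00},m_{01})$ and $(m_{10},m_{11})$;
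\item $\varphi_0(X)\subseteq X$ is spanned by all the coordinates $m_{ij}$.
\end{itemize}
Let $Q=k(t_1,t_2)$. We have a functorial complex, in homological degrees $2,1,0$,
$$\Psi(X)\colon\quad\varphi(X)\otimes Q\longrightarrow(\varphi_1(X)\oplus\varphi_2(X))\otimes Q\longrightarrow\varphi_0(X)\otimes Q.$$
The second map sends $(a,b)\in\varphi_i(X)$ to $b-t_ia$, and the first sends $m$ to
$$\big((m_{01},m_{11})-t_2(m_{00},m_{10}),\ \ t_1(m_{00},m_{01})-(m_{10},m_{11})\big).$$
For $X=G$, each of the four functors takes a value isomorphic to $U$. The complex $\Psi(G)$ is the Koszul complex of $z_1-t_1,z_2-t_2$ on $U[t_1,t_2]$, with the nonzero elements of $k[t_1,t_2]$ inverted. These elements act invertibly on $U$ through $t_i\mapsto z_i$. Hence the homology of $\Psi(G)$ is $U$, concentrated in degree zero.

By Lemma \ref{lem:matrix}(1), choose $M$ such that the four functors are exact on $M$-exact sequences. Suppose that $M$ is a summand of a generator-cogenerator $V$ with $\gldim\End(V)\le3$. Since $k$ is algebraically closed, $\End_{\La_L}(V_L)=\End(V)_L$ has the same global dimension, and every module in $\add V_L$ is extended from $\add V$. Lemma \ref{lem:quoted}(1) gives a $V_L$-exact sequence
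$$0\ra(V_1)_L\ra(V_0)_L\ra G\ra0\quad\text{with }V_0,V_1\in\add V.$$
It is $M$-exact over $\La$. Applying $\Psi$ and taking homology, we get an exact sequence of modules over $O=L\otimes Q$:
$$0\ra L\otimes H_0\Psi(V_1)\ra L\otimes H_0\Psi(V_0)\ra U\ra0.$$
The first two terms are free, so $\pd_OU\le1$. On the other hand, $O$ is a localization of $L[t_1,t_2]$, and $U$ is a nonzero $O$-module of finite dimension over $L$. At a maximal ideal in its support, $U$ is a nonzero module of finite length over a regular local ring of dimension two. Thus $\pd_OU=2$, a contradiction.
\end{proof}

\begin{para}{\bf Proof of Theorem \ref{thm:main}.}
(1) Let $\La$ be wild. By Propositions \ref{prop:three} and \ref{prop:wild}, it has a $K$-generic module. Proposition \ref{prop:universal} gives the assertion.

(2) Let $\La$ be tame. A $K$-generic module is generic and its endomorphism ring has a residue field of transcendence degree three. By Lemma \ref{lem:CB}(1), no such module exists. Proposition \ref{prop:three} shows that $\End(M)\cong e\Gamma e$ for an algebra $\Gamma$ of global dimension at most three and an idempotent $e\in\Gamma$. Now apply Lemma \ref{lem:quoted}(3).\hfill$\Box$
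\end{para}

\section{\bf Applications}

We need the following well-known property of projective idempotent ideals.

\begin{lem}\label{lem:pd}
Let $I$ be an idempotent ideal of a finite-dimensional algebra $R$ which is projective as a right module, and let $B=R/I$. Then $\pd_BX\le\pd_RX\le\pd_BX+1$ for every $B$-module $X$. In particular, $\findim B\le\findim R$.
\end{lem}
\begin{proof}
We have $\pd_RB\le1$, which gives the second inequality. Together with $\Tor_1^R(B,B)=I/I^2=0$, it also gives $\Tor_i^R(B,B)=0$ for all $i\ge1$. Computing with a free resolution of $X$ over $B$, we get $\Tor_i^R(X,B)=0$ for $i\ge1$. Hence $-\otimes_RB$ turns a projective resolution of $X$ over $R$ into one over $B$. This proves the first inequality.
\end{proof}

\begin{para}\label{pf:findim}{\bf Proof of Theorem \ref{thm:findim}.}
$(1)\Rightarrow(2)$ is Theorem \ref{thm:main}(2).

$(2)\Rightarrow(1)$. By \cite{OAI}, there is a finite-dimensional complex algebra $B$ whose finite-dimensional modules have unbounded finite projective dimensions. Passing to the opposite algebra if necessary, we may take these to be right modules. If $\La$ were wild, Theorem \ref{thm:main}(1) and Lemma \ref{lem:pd} would give $M\in\md\La$ with $\findim\End(M)=\infty$.

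$(2)\Leftrightarrow(3)\Leftrightarrow(4)$ holds for each $R$ separately, by the theorem of Wang, Li and Hu \cite[Theorem 1.2]{WLH} recalled in the introduction.\hfill$\Box$
\end{para}

\begin{exa}
The algebra $\mathbb C[x,y]/(x^2,y^2)$ is tame, whereas $\mathbb C[x,y]/(x^2,y^3)$ is wild \cite{Dr72}. Thus the common centralizer of two commuting complex matrices $X,Y$ with $X^2=Y^2=0$ always has finite little finitistic dimension. In contrast, there are commuting complex matrices with $X^2=Y^3=0$ whose common centralizer has infinite little finitistic dimension.
\end{exa}

Let $R$ be a finite-dimensional algebra. A module $\omega\in\md R$ is \emph{Wakamatsu tilting} if $\Ext_R^{\ge1}(\omega,\omega)=0$ and there are exact sequences
$$0\ra Z_i\ra\omega_i\ra Z_{i+1}\ra0\quad(i\ge0)$$
with $Z_0=R$, $\omega_i\in\add\omega$ and $\Ext_R^{\ge1}(Z_i,\omega)=0$. Such a module is \emph{tilting} if $\pd_R\omega<\infty$ and $R$ has a finite coresolution by modules in $\add\omega$.

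\begin{para}\label{pf:wak}{\bf Proof of Corollary \ref{cor:wak}.}
By Theorem \ref{thm:main}(2), $R$ has finite little finitistic dimension on both sides.

(1) We use the argument of Mantese and Reiten \cite{MR}. Put $d=\findim R$. If $\pd_R\omega<\infty$, then each $Z_i$ has finite projective dimension, so $\pd_RZ_i\le d$. Dimension shifting gives
$$\Ext_R^1(Z_{d+1},Z_d)\cong\Ext_R^{d+1}(Z_{d+1},R)=0.$$
Hence $Z_d\in\add\omega$, and $\omega$ is tilting.

(2) By \cite[Proposition 6.10]{AR}, an Artin algebra with finite self-injective dimension on one side is Gorenstein if its little finitistic dimensions are finite.\hfill$\Box$
\end{para}

\end{document}
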